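# Convergence rates of monotone schemes for degenerate Isaacs equations in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an algebraic error estimate for monotone approximations of second-order Isaacs equations in two space dimensions, assuming neither convexity nor nondegeneracy. Suppose that a stable monotone scheme has stencil radius and consistency error of order $h$. Its maximum-norm error is then $O(h^{1/15})$ for the Cauchy problem, and $O(h^{\kappa/15})$ for the stationary problem with a $\kappa$-Hölder solution. The main tool is a stabilized form from the finite element analysis of equations with Cordes coefficients. It bounds the third derivatives of a regularized solution by a fixed power of the regularization parameter. Finite difference and semi-Lagrangian schemes are treated as examples.

## 1. Introduction

Let $T>0$. We study the Isaacs equation
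$$\partial_tu+F(t,x,u,\nabla u,D^2u)=0\quad\text{in }(0,T]\times\mathbb R^2,\qquad u(0,\cdot)=u_0,\tag{1.1}$$
where $\mathcal A$ and $\mathcal B$ are nonempty sets and
$$F(t,x,r,p,M):=\inf_{\alpha\in\mathcal A}\sup_{\beta\in\mathcal B}\big\{-a^{\alpha\beta}:M-b^{\alpha\beta}\cdot p+c^{\alpha\beta}r-f^{\alpha\beta}\big\}.$$
The coefficients are functions of $(t,x)$, and $a^{\alpha\beta}=\sigma^{\alpha\beta}(\sigma^{\alpha\beta})^T$ with a $2\times m$ matrix $\sigma^{\alpha\beta}$. The rank of $a^{\alpha\beta}$ may change with the point and the controls, and may be zero. For time-independent coefficients we also consider
$$F(x,u,\nabla u,D^2u)=0\quad\text{in }\mathbb R^2.\tag{1.2}$$

These equations govern the values of two-player zero-sum stochastic differential games [16]. By the theorem of G. Barles and P. E. Souganidis [3], stable, monotone and consistent schemes converge to their viscosity solutions. That theorem gives no rate.

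When $\mathcal A$ is a single point, (1.1) is a Hamilton–Jacobi–Bellman (HJB) equation, and rates are known even for degenerate diffusion. They go back to N. V. Krylov [23] and were developed by G. Barles and E. R. Jakobsen [1, 2]. The proofs smooth a subsolution by convolution, which requires $F$ to be convex.

For nonconvex uniformly elliptic equations, an algebraic rate was obtained by L. A. Caffarelli and P. E. Souganidis [9]. N. V. Krylov [24] and O. Turanova [30, 31] extended it to variable coefficients and to uniformly parabolic equations. In these results the exponent depends on the ellipticity constants, so they do not pass to the degenerate limit. For degenerate nonconvex equations, rates are known in one space dimension [18], for obstacle problems with a convex differential operator [5, 19], and for nonlocal diffusion [4]. To our knowledge, an error estimate for general degenerate second-order Isaacs equations has remained open in every dimension greater than one.

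A separate line of work concerns Galerkin methods for uniformly elliptic equations with Cordes coefficients; see I. Smears and E. Süli [27] and, for Isaacs equations, [7, 22]. Following [27], Y. Cai, H. Guo and Z. Zhang [10] stabilize a virtual element method with the form
$$\tfrac12\big[(D^2w,D^2v)-(\Delta w,\Delta v)\big].$$
Coercivity then follows from an inequality that holds point by point, and no Miranda–Talenti estimate is needed. A pointwise inequality can be multiplied by a cutoff function and applied to functions that satisfy no boundary condition. The cost of the stabilization is then given by a classical identity.

**Lemma 1.1.** *For $\zeta\in C_c^\infty(\mathbb R^2)$ and $w\in C^2(\mathbb R^2)$,*
$$\int\zeta\,\big(|D^2w|^2-|\Delta w|^2\big)=\int\big(\zeta_{11}w_2^2-2\zeta_{12}w_1w_2+\zeta_{22}w_1^2\big),$$
*where subscripts denote partial derivatives.*

Indeed, for smooth $w$ we have $|D^2w|^2-|\Delta w|^2=(w_2^2)_{11}-2(w_1w_2)_{12}+(w_1^2)_{22}$, and the general case follows by density.

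In this paper we use the stabilized form to settle the problem in two space dimensions (Theorems 4.5 and 5.1). Three difficulties have to be overcome.

First, the equation must be regularized without losing the exponent. We add a small viscosity, as was done in one dimension in [18]. Every positive definite $2\times2$ matrix satisfies the Cordes condition, a fact familiar from [29]. Hence the stabilized form controls third derivatives in $L^2$, and the viscosity affects only the constant.

Second, a parabolic equation in two space dimensions need not satisfy a parabolic Cordes condition. We therefore replace the time derivative by a backward difference, in the spirit of [13], and work with planar elliptic problems.

Third, an $L^2$ bound does not control the consistency error at a prescribed point. Following the strategy of [9], which builds on R. Jensen's lemma [21], we show that the set of contact points is too large to consist of irregular points only. At a regular contact point we construct the matrices of the Crandall–Ishii lemma [12] explicitly. As a result, no regularity of the numerical solution is needed.

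Section 2 recalls the facts on viscosity solutions that we use. Section 3 describes the class of schemes and proves an abstract error bound. Sections 4 and 5 derive the error estimates for (1.1) and (1.2). Two families of schemes are examined in Section 6, and Section 7 concludes.

## 2. Review of the viscosity solution to the Isaacs equation

We write $|\cdot|$ for the Euclidean and Frobenius norms, and $B_R(x)$ for an open disc.

**Assumption 2.1.** There are constants $K\ge1$ and $\lambda\ge0$ such that $c^{\alpha\beta}\ge\lambda$, and every $\phi\in\{\sigma^{\alpha\beta},b^{\alpha\beta},c^{\alpha\beta},f^{\alpha\beta},u_0\}$ satisfies
$$|\phi|\le K,\qquad|\phi(t,x)-\phi(s,y)|\le K\big(|x-y|+|t-s|^{1/2}\big).$$

This assumption is in force throughout. For $t>T$ we freeze the coefficients at their values at time $T$. Unless stated otherwise, $C$ denotes a constant depending only on $K$ and $T$.

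**Lemma 2.2.** *The operator $F$ has the following properties, and so does $-F(t,x,-r,-p,-M)$.*

*(i) If $r\ge r'$, then $F(t,x,r,p,M)-F(t,x,r',p,M)\ge\lambda(r-r')$.*

*(ii) $F(t,x,r,p,M)-F(t,x,r,p,N)=-A:(M-N)$ for some matrix $0\le A\le K^2I$, which depends on the arguments.*

*(iii) $|F(t,x,0,0,0)|\le K$, and*
$$|F(t,x,r,p,M)-F(t,y,r',p',M)|\le C\big(|r-r'|+|p-p'|+|x-y|(1+|r|+|p|+|M|)\big).$$

*(iv) Suppose that $\xi\cdot X\xi-\eta\cdot Y\eta\le\ell|\xi-\eta|^2$ for all $\xi,\eta\in\mathbb R^2$, where $\ell\geq0$. With $d:=|x-y|+|t-s|^{1/2}$,*
$$F(s,y,r,p,Y)-F(t,x,r,p,X)\le C\big(\ell d^2+d(1+|r|+|p|)\big).$$

*Proof.* A difference of two inf-sup expressions, or of two sup-inf expressions, lies between the infimum and the supremum of the termwise differences. This gives (i) and (iii). It also gives (ii), with $A$ in the closed convex hull of the matrices $a^{\alpha\beta}(t,x)$. For (iv), take for $\xi$ and $\eta$ corresponding columns of $\sigma^{\alpha\beta}(t,x)$ and $\sigma^{\alpha\beta}(s,y)$, and sum over the columns. ∎

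The next result is standard; see [12, 16, 17, 20].

**Theorem 2.3.** *Problem (1.1) has a unique bounded uniformly continuous viscosity solution $u$. If the coefficients do not depend on $t$ and $\lambda>0$, then (1.2) has a unique bounded continuous viscosity solution. It belongs to $C^{0,\kappa}(\mathbb R^2)$ for some $\kappa\in(0,1]$, with $\kappa=1$ when $\lambda$ is large enough relative to the Lipschitz constants of $\sigma^{\alpha\beta}$ and $b^{\alpha\beta}$.*

After enlarging $K$, we may assume $|u|\le K$. We also recall that the viscosity inequalities for (1.1) hold at a point $(t,x)$ with $0<t\le T$ as soon as the test function touches $u$ in a backward neighborhood of that point.

Finally, we need a known qualitative regularity result in the plane. None of its constants enters our estimates.

**Lemma 2.4.** *Let $\delta,\tau>0$, fix $t$, and let $w$ be bounded and Lipschitz. The equation*
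$$\frac{v-w}{\tau}+F(t,x,v,\nabla v,D^2v)-\delta\Delta v=0\quad\text{in }\mathbb R^2$$
*satisfies the comparison principle for bounded sub- and supersolutions. It has a unique bounded viscosity solution, and this solution belongs to $C^2(\mathbb R^2)$.*

*Proof.* Comparison and existence are contained in [12, 17]. By uniform ellipticity, $v$ has a locally Hölder continuous gradient [28]. Inserting $v$ and $\nabla v$ into the coefficients gives a uniformly elliptic equation $G(x,D^2v)=0$ with Hölder dependence on $x$. In the plane, uniformly elliptic equations with constant coefficients have interior $C^{2,\nu}$ estimates, for some $\nu>0$, without any convexity; see [26] and [15, Chapter 4]. Caffarelli's perturbation theorem [8, Theorem 8.1] then gives $v\in C^2$. ∎

## 3. The monotone scheme framework

We now state our hypotheses on the scheme, and bound its error in terms of an auxiliary sequence of functions.

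Let $0<h\le1$. Let $\mathcal G\subset[0,T]\times\mathbb R^2$ be a closed set, called the grid. Initial values are prescribed on a subset $\mathcal G^0\subset\mathcal G\cap\{t\le h\}$ that contains $\mathcal G\cap\{t=0\}$. Set
$$N_h(t,x):=\mathcal G\cap\big([t-h,t]\times\overline{B_h(x)}\big).$$
A *test polynomial* at $(t,x)$ is a function
$$P(s,y)=r+q(s-t)+p\cdot(y-x)+\tfrac12(y-x)\cdot X(y-x),$$
and we write $\|P\|:=1+|r|+|q|+|p|+|X|$. We consider schemes of the form
$$S_h[u_h](t,x)=0\qquad\forall(t,x)\in\mathcal G\setminus\mathcal G^0.\tag{3.1}$$

**Assumption 3.1.** The following conditions hold for $(t,x)\in\mathcal G\setminus\mathcal G^0$.

1. *Monotonicity.* If $\phi\le\psi$ on $N_h(t,x)$ and $\phi(t,x)=\psi(t,x)$, then $S_h[\phi](t,x)\ge S_h[\psi](t,x)$.
2. *Consistency.* Every test polynomial at $(t,x)$ satisfies
$$|S_h[P](t,x)-q-F(t,x,r,p,X)|\le Kh\|P\|.$$
3. *Stability.* The solution $u_h$ of (3.1) is continuous on $\mathcal G$, and $|u_h|\le K$.

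Continuity is automatic on a discrete grid. We use these conditions only through the following notion, a variant of the one introduced in [9].

**Definition 3.2.** A continuous function $U:\mathcal G\to[-K,K]$ is an *$h$-subsolution* if
$$q+F(t,x,r,p,X)\le Kh\|P\|$$
whenever $(t,x)\in\mathcal G\setminus\mathcal G^0$ and $P$ is a test polynomial at $(t,x)$ with $P(t,x)=U(t,x)$ and $P\ge U$ on $N_h(t,x)$. It is an *$h$-supersolution* if $P\le U$ implies, in the same way, that the left-hand side is at least $-Kh\|P\|$. An *$h$-solution* has both properties.

Under Assumption 3.1, $u_h$ is an $h$-solution. The exact solution $u$ is an $h$-solution as well, with $\mathcal G=[0,T]\times\mathbb R^2$ and $\mathcal G^0=\{0\}\times\mathbb R^2$.

Both will be compared with the same auxiliary sequence. For a small parameter $\rho>0$, put
$$\delta:=\rho^2,\qquad\tau:=\rho^4,\qquad t_k:=k\tau,\qquad0\le k\le N:=\lfloor(T+1)/\tau\rfloor.$$
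For $v\in C^2(\mathbb R^2)$ and $\Theta>0$, we call $y$ a *$\Theta$-regular point* of $v$ if
$$\big|v(y+\xi)-v(y)-\nabla v(y)\cdot\xi-\tfrac12\xi\cdot D^2v(y)\xi\big|\le\Theta|\xi|^3\qquad\forall\,|\xi|\le1.$$

**Assumption 3.3.** There are functions $v^0=u_0$ and $v^1,\dots,v^N\in C^2(\mathbb R^2)$, and a constant $C_1=C_1(K,T)$, with the following properties.

1. For $k\ge1$,
$$\frac{v^k-v^{k-1}}{\tau}+F(t_k,x,v^k,\nabla v^k,D^2v^k)-\delta\Delta v^k=0\quad\text{in }\mathbb R^2.\tag{3.2}$$
2. We have $|v^k|\le C_1$, $|\nabla v^k|\le C_1$ and $|v^k-v^j|\le C_1|t_k-t_j|^{1/2}$.
3. For $k\ge1$ and $\Theta>0$, the points of any disc of radius $3$ that are not $\Theta$-regular for $v^k$ form a set of outer measure at most $C_1\rho^{-16}\Theta^{-2}$.

This assumption is verified in Section 4. It leads to the following abstract error bound.

**Lemma 3.4.** *Let Assumption 3.3 hold, let $\rho\le\rho_0(K,T)$, and let $h\le\rho^{15}$. If $U$ is an $h$-solution and $E_0:=\sup_{\mathcal G^0}|U-u_0|$, then*
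$$|U(t,x)-v^{\lfloor t/\tau\rfloor}(x)|\le E_0e^{-\lambda t}+C\rho\qquad\forall(t,x)\in\mathcal G.$$

*Proof.* We bound $U-v^{\lfloor t/\tau\rfloor}$ from above. The lower bound follows by changing the signs of $U$ and $v^k$, since we use only the properties in Lemma 2.2. Note that $E_0\le2K$ and $\lambda\le K$.

Put $\theta:=(2+3C_1)\rho^2$, and let $L\ge1$ be a constant to be fixed in Step 4. Until then, no constant depends on $L$. For $(t,x)\in\mathcal G$, $0\le k\le N$ and $y,z\in\mathbb R^2$, define
$$\psi_k(t):=E_0e^{-\lambda t}+L\rho t+\frac{(t+\theta-t_k)^2}{2\rho^3},$$
$$\Phi(t,x,k,y):=U(t,x)-v^k(y)-\frac{|x-y|^2}{2\rho}-\psi_k(t),\qquad\Phi_z:=\Phi-\frac\rho2|y-z|^2.$$
Let $\mu:=\sup\Phi$. We shall prove that $\mu\le C\rho$.

*Step 1: location of the maximizers.* Choose a point where $\Phi\ge\mu-\rho$, and call its last coordinate $\bar y$. For every $z\in B_1(\bar y)$, the function $\Phi_z$ attains its maximum, which is at least $\mu-\frac32\rho$. Any maximizer $(t,x,k,y)$ therefore satisfies
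$$\Phi(t,x,k,y)\ge\mu-\tfrac32\rho,\qquad|y-z|\le\sqrt3,\qquad y\in B_3(\bar y).$$

Let $s:=|t+\theta-t_k|$, and choose $j$ with $|t+\theta-t_j|\le\tau$. Comparing the indices $k$ and $j$ gives
$$s^2\le\tau^2+2C_1\rho^3(s+\tau)^{1/2}.$$
If $s\ge\rho^2$, the right-hand side is at most $(1+3C_1)\rho^2s$. Hence $s\le\theta-\rho^2$ in all cases, so that
$$\rho^2\le t_k-t\le2\theta.\tag{3.3}$$
In particular $k\ge1$, and $v^k$ is twice differentiable. Maximality in $y$ now yields
$$p:=\frac{x-y}{\rho}=\nabla v^k(y)+\rho(y-z),\qquad Y:=D^2v^k(y)\ge-\frac2\rho I.\tag{3.4}$$
Thus $|p|\le C$ and $|x-y|\le C\rho$.

Suppose that some maximizer has $(t,x)\in\mathcal G^0$. Then $t\le h$ and $t_k\le C\rho^2$, so that
$$U(t,x)-v^k(y)\le E_0+C\rho,\qquad\psi_k(t)\ge E_0-2K^2h.$$
It follows that $\mu\le C_2\rho$, for a constant $C_2=C_2(K,T)$ which we take to be at least $2$.

From now on we assume that $\mu>C_2\rho$ and seek a contradiction. Every maximizer then has $\Phi>0$, and
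$$(t,x)\notin\mathcal G^0,\qquad U(t,x)-v^k(y)\ge E_0e^{-\lambda t}.\tag{3.5}$$

*Step 2: the inequality for $v^k$.* Put $q_0:=(t+\theta-t_k)/\rho^3$, so that $|q_0|\le C/\rho$. Comparing the indices $k$ and $k-1$ gives
$$\frac{v^k(y)-v^{k-1}(y)}{\tau}\le q_0+\frac{\tau}{2\rho^3}=q_0+\frac\rho2.$$
With $F_0:=F(t_k,y,v^k(y),\nabla v^k(y),Y)$, equation (3.2) implies
$$\rho^2\operatorname{tr}Y\le q_0+F_0+\frac\rho2.$$
By (3.4), $\operatorname{tr}Y\ge-4/\rho$. By (3.4) and Lemma 2.2(ii) and (iii), $F_0\le C/\rho$. We conclude that every maximizer satisfies
$$q_0+F_0\ge-5\rho,\qquad|Y|\le C\rho^{-3}.\tag{3.6}$$

*Step 3: a regular maximizer.* For $k\ge1$, let $\mathcal C_k$ be the set of points $y$ such that $(t,x,k,y)$ maximizes $\Phi_z$ for some $(t,x)\in\mathcal G$ and some $z\in B_1(\bar y)$. By (3.6) and the continuity of $D^2v^k$, each $y_0\in\mathcal C_k$ has a radius $R>0$ such that $|D^2v^k|\le C\rho^{-3}$ on $B_{3R}(y_0)$.

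Let $y_1,y_2\in\mathcal C_k\cap B_R(y_0)$, with associated points $z_1,z_2$ and maximum values $\mu_1,\mu_2$. The function $\varphi:=\Phi_{z_1}-\Phi_{z_2}$ depends only on $y$. It is affine, with gradient $\rho(z_1-z_2)$.

Freeze the variables $(t,x,k)$ of the second maximizer. On $B_{3R}(y_0)$, Taylor's formula gives $\Phi_{z_2}\ge\mu_2-C\rho^{-3}|y-y_2|^2$, and hence
$$\mu_1\ge\mu_2-C\rho^{-3}|y-y_2|^2+\varphi(y).$$
Evaluating $\Phi_{z_2}$ at the first maximizer gives $\mu_2\ge\mu_1-\varphi(y_1)$. Adding the two inequalities, we obtain
$$\rho(z_1-z_2)\cdot(y-y_1)\le C\rho^{-3}|y-y_2|^2\qquad\forall y\in B_{3R}(y_0).$$
Take $y-y_1$ in the direction of $z_1-z_2$, and let its length decrease to $|y_1-y_2|$. This shows that
$$|z_1-z_2|\le C\rho^{-4}|y_1-y_2|.$$

Thus $z$ is a locally Lipschitz function of $y\in\mathcal C_k$, and this map increases outer measure by a factor of at most $C\rho^{-8}$. The images of the sets $\mathcal C_k$ cover $B_1(\bar y)$, and there are at most $C\rho^{-4}$ of them. Consequently, some $\mathcal C_k$ has outer measure at least $\rho^{12}/C$.

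By Assumption 3.3(3), this set contains a $\Theta$-regular point of $v^k$, where $\Theta=C\rho^{-14}$ with $C$ large enough. We fix the corresponding $z$ and maximizer $(t,x,k,y)$, and note that
$$\Theta h\le C\rho.\tag{3.7}$$

*Step 4: the inequality for $U$.* Let $B:=(I+\rho Y/3)^{-1}$ and $X:=YB$. By (3.4), $|B\xi|\le3|\xi|$ and $|X|\le C/\rho$. Moreover,
$$\xi\cdot X\xi=\min_{\eta\in\mathbb R^2}\Big\{\eta\cdot Y\eta+\frac3\rho|\xi-\eta|^2\Big\},\tag{3.8}$$
and the minimum is attained at $\eta=B\xi$.

For $(t',x+\xi)\in N_h(t,x)$ we use
$$\Phi_z(t',x+\xi,k,y+B\xi)\le\Phi_z(t,x,k,y),$$
and expand $v^k$ at the regular point $y$. By (3.4), the terms that are linear in $\xi$ add up to $p\cdot\xi$. Using (3.7) and (3.8), we find
$$
\begin{aligned}
U(t',x+\xi)-U(t,x)&\le p\cdot\xi+\tfrac12B\xi\cdot YB\xi+\frac{|\xi-B\xi|^2}{2\rho}+\frac\rho2|B\xi|^2+\Theta|B\xi|^3+\psi_k(t')-\psi_k(t)\\
&\le p\cdot\xi+\tfrac12\xi\cdot(X+C\rho I)\xi+\psi_k(t')-\psi_k(t).
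\end{aligned}
$$
Since $\psi_k''\le C\rho^{-3}$ and $0\le t-t'\le h$, we have $\psi_k(t')-\psi_k(t)\le q(t'-t)$ with
$$q:=\psi_k'(t)-C\rho^{-3}h=q_0+L\rho-\lambda E_0e^{-\lambda t}-C\rho^{-3}h.$$

We have thus found a test polynomial that touches $U$ from above on $N_h(t,x)$. It satisfies $\|P\|\le C/\rho+L\rho$. By (3.5), Definition 3.2 applies and gives
$$q_0+L\rho-\lambda E_0e^{-\lambda t}+F(t,x,U(t,x),p,X+C\rho I)\le C\rho+KhL\rho.\tag{3.9}$$

By (3.3) and (3.4), $|x-y|+|t-t_k|^{1/2}\le C\rho$ and $|p-\nabla v^k(y)|\le C\rho$. By (3.8), Lemma 2.2(iv) applies with $\ell=3/\rho$. Together with (3.5) and the other parts of that lemma, this yields
$$F(t,x,U(t,x),p,X+C\rho I)\ge F_0+\lambda E_0e^{-\lambda t}-C\rho.$$
Inserting this bound and (3.6) into (3.9), we arrive at $L(1-Kh)\le C$. Since $Kh\le\frac12$ for small $\rho$, the choice $L=2C+1$ gives a contradiction.

*Step 5: conclusion.* We have shown that $\mu\le C_2\rho$. Given $(t,x)\in\mathcal G$, evaluate $\Phi$ at $y=x$ and at an index $j$ with $|t+\theta-t_j|\le\tau$. This gives
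$$U(t,x)\le v^j(x)+E_0e^{-\lambda t}+C\rho.$$
Finally, $|v^j-v^{\lfloor t/\tau\rfloor}|\le C\rho$ by Assumption 3.3(2). ∎

## 4. The time-dependent equation

In this section we verify Assumption 3.3 and derive the error estimate for (1.1).

### 4.1. The regularized problem

**Lemma 4.1.** *For $\rho\le\rho_0(K,T)$, there are functions $v^k$ satisfying conditions (1) and (2) of Assumption 3.3.*

*Proof.* We argue by induction on $k$. If $v^{k-1}$ is bounded and Lipschitz, Lemma 2.4 provides a bounded solution $v^k\in C^2$ of (3.2). Comparison with constants gives $\|v^k\|_\infty\le\|v^{k-1}\|_\infty+K\tau$, and hence $\|v^k\|_\infty\le C$.

Let $L_{k-1}$ be a Lipschitz constant of $v^{k-1}$, and write $v=v^k$. Suppose that, for some $\ell>0$,
$$\omega:=\sup_{x,y}\big(v(x)-v(y)-\ell|x-y|\big)>0.$$
Subtract $\vartheta\big(\sqrt{1+|x|^2}+\sqrt{1+|y|^2}\big)$ from the expression in parentheses. For small $\vartheta>0$, the result attains its maximum at a pair $x\ne y$ with
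$$v(x)-v(y)\ge\ell|x-y|+\omega/2.$$
There, $\nabla v(x)$ and $\nabla v(y)$ are within $\vartheta$ of $\ell(x-y)/|x-y|$. The matrices $X:=D^2v(x)-\vartheta I$ and $Y:=D^2v(y)+\vartheta I$ satisfy
$$\xi\cdot X\xi-\eta\cdot Y\eta\le\frac{\ell}{|x-y|}|\xi-\eta|^2\qquad\forall\xi,\eta\in\mathbb R^2.$$
In particular, $\operatorname{tr}X\le\operatorname{tr}Y$. Subtracting the equations (3.2) at $x$ and $y$ and using Lemma 2.2, we get
$$v(x)-v(y)\le\big(L_{k-1}+C\tau(1+\ell)\big)|x-y|+C\vartheta.$$
For $\ell=(L_{k-1}+C\tau)/(1-C\tau)$ and small $\vartheta$, this is a contradiction. Hence this value of $\ell$ is a Lipschitz constant of $v^k$. Since $k\tau\le T+1$, iteration gives $|\nabla v^k|\le C$.

Finally, let $j<k$ and $R:=(t_k-t_j)^{1/2}$. Let $w$ be a mollification of $v^j$ at scale $R$, so that
$$|w-v^j|\le CR,\qquad|w|+|\nabla w|\le C,\qquad|D^2w|\le C/R.$$
For $C'$ large enough, the sequences $w\pm\big(CR+C'(t_i-t_j)/R\big)$, $i\ge j$, are a supersolution and a subsolution of (3.2). Comparison at each step gives $|v^k-v^j|\le CR$. ∎

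### 4.2. Stability analysis and error estimate

We begin with the pointwise coercivity of the stabilized form. Inequality (4.1) below is the one used in [10], in the case without lower-order terms. For our purpose, its dependence on the smallest eigenvalue has to be made explicit.

**Lemma 4.2.** *Let $A$ and $M$ be symmetric $2\times2$ matrices with $\delta I\le A\le\Lambda I$. Then*
$$\frac{\delta}{4\Lambda}|M|^2\le\frac{2}{\delta^2}|A:M|^2+\frac12\big(|M|^2-(\operatorname{tr}M)^2\big).$$

*Proof.* Put $\gamma:=\operatorname{tr}A/|A|^2$ and $\varepsilon:=2\det A/|A|^2$. Since $(\operatorname{tr}A)^2=|A|^2+2\det A$, we have the Cordes identity $|\gamma A-I|^2=1-\varepsilon$. Therefore
$$\gamma(A:M)\operatorname{tr}M\ge(\operatorname{tr}M)^2-\sqrt{1-\varepsilon}\,|M||\operatorname{tr}M|\ge\frac12(\operatorname{tr}M)^2-\frac{1-\varepsilon}{2}|M|^2,$$
that is,
$$\gamma(A:M)\operatorname{tr}M+\frac12\big(|M|^2-(\operatorname{tr}M)^2\big)\ge\frac\varepsilon2|M|^2.\tag{4.1}$$
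Because $|\operatorname{tr}M|\le\sqrt2|M|$, the first term is at most $\frac\varepsilon4|M|^2+2\gamma^2\varepsilon^{-1}|A:M|^2$. It remains to observe that
$$\varepsilon\ge\frac\delta\Lambda,\qquad\frac{\gamma^2}{\varepsilon}=\frac{(\operatorname{tr}A)^2}{2|A|^2\det A}\le\frac1{\det A}\le\frac1{\delta^2}.\qquad∎$$

In the next two proofs, all discs written without a center are concentric.

**Lemma 4.3.** *The functions of Lemma 4.1 belong to $H^3_{\rm loc}(\mathbb R^2)$ for $k\ge1$. On every disc $B_4$ of radius $4$,*
$$\|D^3v^k\|_{L^2(B_4)}^2\le C\rho^{-16}.$$

*Proof.* Suppose that $w\in C^2(\mathbb R^2)$, and that at each point $|A:D^2w|\le g$ for some matrix $A$ with $\delta I\le A\le(K^2+1)I$. Apply Lemma 4.2 with $M=D^2w$. Multiply by a nonnegative cutoff function that equals one on $B_R$ and is supported in $B_{R+1}$, integrate, and use Lemma 1.1. For $1\le R\le6$, this gives
$$\|D^2w\|^2_{L^2(B_R)}\le C\big(\delta^{-3}\|g\|^2_{L^2(B_{R+1})}+\delta^{-1}\|\nabla w\|^2_{L^2(B_{R+1})}\big).\tag{4.2}$$
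No measurability of $A$ is needed, because it has been eliminated before integration.

Write $v=v^k$ and $d_\tau:=(v^k-v^{k-1})/\tau$. By Lemma 4.1, $|d_\tau|\le C\tau^{-1/2}=C\rho^{-2}$, and $d_\tau$ has Lipschitz constant at most $C\tau^{-1}=C\rho^{-4}$. By Lemma 2.2(ii), equation (3.2) can be written as
$$(A+\delta I):D^2v=d_\tau+F(t_k,x,v,\nabla v,0),\qquad0\le A\le K^2I.$$
Thus (4.2) applies to $v$ with $g=C\rho^{-2}$, and
$$\|D^2v\|^2_{L^2(B_6)}\le C\rho^{-10}.\tag{4.3}$$

Next, let $0<|z|\le1$ and $w:=(v(\cdot+z)-v)/|z|$. Subtract the equations (3.2) at $x+z$ and $x$. By Lemma 2.2(ii) and (iii), at each point there is a matrix $0\le A\le K^2I$ with
$$|(A+\delta I):D^2w|\le g:=C\big(\rho^{-4}+|\nabla w|+|D^2v|\big).$$
Since $\|\nabla w\|_{L^2(B_5)}\le\|D^2v\|_{L^2(B_6)}$, estimate (4.3) gives $\|g\|^2_{L^2(B_5)}\le C\rho^{-10}$. A second application of (4.2) yields
$$\|D^2w\|^2_{L^2(B_4)}\le C\rho^{-16},$$
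uniformly in $z$. The claim follows on letting $z\to0$. ∎

The passage from this bound to pointwise expansions is a standard maximal function argument.

**Lemma 4.4.** *The functions of Lemma 4.1 satisfy condition (3) of Assumption 3.3.*

*Proof.* Write $v=v^k$, and let $\mathcal M$ be the Hardy–Littlewood maximal function of $|D^3v|\mathbf 1_{B_4}$. By Lemma 4.3 and the $L^2$ maximal inequality,
$$|\{\mathcal M>s\}|\le C\rho^{-16}s^{-2}\qquad\forall s>0.$$

Let $y\in B_3$ satisfy $\mathcal M(y)\le s$, and let $0<R\le1$. In the plane, $W^{3,1}$ embeds into $L^\infty$. By the Bramble–Hilbert lemma and scaling, there is a quadratic polynomial $Q_R$ with
$$\|v-Q_R\|_{L^\infty(B_R(y))}\le CR\int_{B_R(y)}|D^3v|\le CsR^3.$$
Hence $|D^j(Q_R-Q_{R/2})(y)|\le CsR^{3-j}$ for $j=0,1,2$. Summing over dyadic radii, we find a quadratic polynomial $Q$ with
$$|v(y+\xi)-Q(y+\xi)|\le Cs|\xi|^3\qquad\forall\,|\xi|\le1.$$
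Since $v\in C^2$, $Q$ is the Taylor polynomial of $v$ at $y$. Thus $y$ is $Cs$-regular, and we take $s=\Theta/C$. ∎

Combining Lemmas 3.4, 4.1 and 4.4, we obtain the main result.

**Theorem 4.5.** *Let Assumptions 2.1 and 3.1 hold. Let $u$ be the viscosity solution of (1.1), and let $u_h$ solve (3.1). Then*
$$\sup_{\mathcal G}|u-u_h|\le\sup_{\mathcal G^0}|u_h-u_0|+Ch^{1/15},$$
*where $C$ depends only on $K$ and $T$.*

*Proof.* Put $\rho:=h^{1/15}$. If $\rho>\rho_0$, the estimate follows from $|u|+|u_h|\le2K$. Otherwise, Assumption 3.3 holds by Lemmas 4.1 and 4.4. Apply Lemma 3.4 to $u_h$, and then to $u$, for which $E_0=0$. The sequence $v^k$ is the same in both cases, so the triangle inequality completes the proof. ∎

## 5. The stationary equation

We now assume that the coefficients do not depend on $t$ and that $\lambda>0$. Let $\mathcal G_h\subset\mathbb R^2$ be closed, and let $u_h$ solve $S_h[u_h]=0$ on $\mathcal G_h$. The stationary form of Assumption 3.1 is obtained by deleting $t$ and $q$. No lower bound on the discount factor other than $\lambda>0$ is required.

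**Theorem 5.1.** *Let Assumption 2.1 and the stationary form of Assumption 3.1 hold, with $\lambda>0$. Let $u\in C^{0,\kappa}(\mathbb R^2)$ be the viscosity solution of (1.2). Then*
$$\sup_{\mathcal G_h}|u-u_h|\le Ch^{\kappa/15},$$
*where $C$ depends only on $K$, $\lambda$ and $\|u\|_{C^{0,\kappa}}$.*

*Proof.* Take $T=1$, and regard $u_h$ as a time-independent function on $\mathcal G:=[0,1]\times\mathcal G_h$, with $\mathcal G^0:=\{0\}\times\mathcal G_h$. A test polynomial that touches it from above has $q\le0$, and one that touches it from below has $q\ge0$. Hence $u_h$ is an $h$-solution. The same holds for $u$ on $[0,1]\times\mathbb R^2$.

Put $\rho:=h^{1/15}$, which we may assume to be small. Let $w$ be a mollification of $u$ at scale $\rho$. Then
$$|u-w|\le C\rho^\kappa,\qquad|\nabla w|\le\Lambda:=C\rho^{\kappa-1},$$
and we may take $\Lambda\ge1$.

Divide $u$, $u_h$, $w$ and all $f^{\alpha\beta}$ by $\Lambda$. This preserves Definition 3.2, and Assumption 2.1 now holds with $u_0=w/\Lambda$ and the same $K$. Let $v^k$ be the corresponding sequence from Section 4, and put $V:=\Lambda v^{\lfloor1/\tau\rfloor}$. Lemma 3.4 at $t=1$ gives
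$$\sup_{\mathcal G_h}|u_h-V|\le e^{-\lambda}\sup_{\mathcal G_h}|u_h-w|+C\Lambda\rho,\qquad\|u-V\|_\infty\le\|u-w\|_\infty+C\Lambda\rho.$$
The finite quantity $E:=\sup_{\mathcal G_h}|u-u_h|$ therefore satisfies $E\le e^{-\lambda}E+C\rho^\kappa$. Since $\lambda>0$, the result follows. ∎

## 6. Examples

We check Assumption 3.1 for two standard families of schemes. In both, $\mathcal G$ consists of the points of $\Delta t\,\mathbb N_0\times\Delta x\,\mathbb Z^2$ with $t\le T$, and $u_h=u_0$ on $\mathcal G^0=\mathcal G\cap\{t=0\}$. We take $\Delta t,\Delta x\le1$, omit the superscripts $\alpha\beta$, and enlarge $K$ where necessary.

### 6.1. Example 1: finite differences

Following [6, 25], suppose that $a=\sum_ja_j\,e_j\otimes e_j$ with $a_j\ge0$ and a fixed finite set of vectors $e_j\in\mathbb Z^2$. Let $D_i^\pm$ be the one-sided difference quotients, and put
$$D_j^2\phi(x):=\frac{\phi(x+\Delta x\,e_j)-2\phi(x)+\phi(x-\Delta x\,e_j)}{\Delta x^2}.$$
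With $\phi^-:=\phi(t-\Delta t,\cdot)$, the explicit upwind scheme is
$$S_h[\phi]:=\frac{\phi-\phi^-}{\Delta t}+\inf_\alpha\sup_\beta\Big\{-\sum_ja_jD_j^2\phi^--\sum_{i=1}^2\big(b_i^+D_i^+\phi^--b_i^-D_i^-\phi^-\big)+c\phi^--f\Big\},$$
where $b_i^\pm:=\max\{\pm b_i,0\}$. Assume the CFL condition
$$\Delta t\Big(\frac{2\sum_ja_j}{\Delta x^2}+\frac{|b_1|+|b_2|}{\Delta x}+c\Big)\le1.$$
Then the scheme is monotone, and $|u_h|\le K(1+T)$. The second differences are exact on test polynomials, and the remaining terms have error at most $C(\Delta x|X|+\Delta t|q|)$. Thus Assumption 3.1 holds with $h$ proportional to $\Delta x+\Delta t$, and
$$\sup_{\mathcal G}|u-u_h|\le C(\Delta x+\Delta t)^{1/15},$$
where $C$ also depends on the stencil. The weights $a_j$ need not be continuous in $(t,x)$.

### 6.2. Example 2: semi-Lagrangian schemes

The scheme of [11, 14] applies to every diffusion matrix. Let $\sigma_1,\dots,\sigma_m$ be the columns of $\sigma$, and let $\mathcal I$ denote bilinear interpolation. For $K\Delta t\le1$, set
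$$u_h(t,x)=\sup_\alpha\inf_\beta\Big\{\frac{1-c\,\Delta t}{2m}\sum_{j=1}^m\sum_\pm\mathcal Iu_h\big(t-\Delta t,\,x+b\,\Delta t\pm\sqrt{2m\Delta t}\,\sigma_j\big)+f\,\Delta t\Big\}.$$
Let $S_h$ be the difference of the two sides divided by $\Delta t$. All weights are nonnegative, so the scheme is monotone, and $|u_h|\le K(1+T)$.

The stencil radius is at most $C(\Delta t^{1/2}+\Delta x)$. Since $|\mathcal IP-P|\le C\Delta x^2|X|$, the consistency error on a test polynomial is at most $C(\Delta t+\Delta x^2/\Delta t)\|P\|$. Theorem 4.5 gives
$$\sup_{\mathcal G}|u-u_h|\le C\Big(\Delta t^{1/2}+\frac{\Delta x^2}{\Delta t}\Big)^{1/15},$$
where $C$ also depends on $m$.

If the space variable is left continuous and $\mathcal I$ is omitted, the recursion is the dynamic programming equation of a discrete-time game. Its value therefore converges to the solution of (1.1) at the rate $\Delta t^{1/30}$.

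## 7. Conclusion

We have shown that local monotone schemes for planar Isaacs equations converge at an algebraic rate, for both time-dependent and stationary problems, however degenerate the diffusion may be. The stabilized Cordes form is what keeps the exponent independent of the ellipticity of the regularized problem.

We do not claim that the exponent $1/15$ is sharp. The corresponding question in three or more space dimensions is not answered here. In those dimensions a positive definite matrix need not satisfy the Cordes condition, so the proof of Lemma 4.3 does not carry over.
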